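\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Toral eigenfunctions on hyperplanes]
{Restriction of toral eigenfunctions to\\ irrational hyperplanes}
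\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an $L^2$-normalised Laplace eigenfunction of frequency
$\lambda$ on the torus $\T^d$ has $L^2$ norm
$O((\log\lambda)^{(d-1)/2})$ on a unit piece of any hyperplane. Up to the
logarithm, this confirms the flat case of a conjecture of Bourgain and
Rudnick in every dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\geq 2$ and let $\T^d=\R^d/\Z^d$. A Laplace eigenfunction of frequency
$\lambda$ on $\T^d$ is a trigonometric polynomial
\begin{equation}\label{eq:phi}
\phi(x)=\sum_{\xi\in\E}c_\xi e(\xi\cdot x),\qquad
\E=\{\xi\in\Z^d:|\xi|=\lambda\},
\end{equation}
where $e(z)=e^{2\pi iz}$. We write $\|\phi\|_2$ for its norm in $L^2(\T^d)$.
One way to measure how far $\phi$ can concentrate is to compare this with
its $L^2$ norm on a submanifold $\Sigma$. For a hypersurface in a general
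compact manifold, Burq, G\'erard and Tzvetkov \cite{BGT} show that the ratio
of the two norms is $O(\lambda^{1/4})$, and this is sharp on the round
sphere. Much more should be true on the torus. Bourgain and Rudnick
\cite{BR} conjecture that
\begin{equation}\label{eq:BR}
\|\phi\|_{L^2(\Sigma)}\ll_\Sigma\|\phi\|_2
\end{equation}
for every real analytic hypersurface $\Sigma\subset\T^d$. They prove this
when $d\in\{2,3\}$ and $\Sigma$ has nowhere vanishing curvature.

This paper concerns the opposite extreme, in which there is no curvature at
all. We regard $\phi$ as a periodic function on $\R^d$. By a \emph{flat piece
of codimension $j$} we mean the intersection of a ball of radius $1$ with an
affine subspace of dimension $d-j$, and we call it \emph{rational} if this
subspace is parallel to one defined over $\Q$. The flat case was taken up by
Huang and Zhang \cite{HZ}, who obtain:
\begin{itemize}
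\item[---] the bound \eqref{eq:BR} for rational hyperplanes, with a constant
depending on the hyperplane;
\item[---] the same bound with a loss of $(\log\lambda)^{1/2}$, for arbitrary
segments in $\T^2$;
\item[---] the same bound with a loss of $\lambda^{1/12+\eps}$, for arbitrary
planes in $\T^3$.
\end{itemize}
Related trace inequalities are studied by Burq, Germain, Sorella and Zhu
\cite{BGSZ}, and by Zhang and Zhu \cite{ZZ}. To the best of our knowledge,
every previous bound for a general hyperplane loses a fixed power of
$\lambda$ once $d\geq3$.

Our main result removes this power.

\begin{theorem}\label{t:main}
Let $d\geq2$ and let $\Sigma$ be a flat piece of codimension $1$. Then every
eigenfunction $\phi$ of frequency $\lambda\geq2$ satisfies
\[
\|\phi\|_{L^2(\Sigma)}\ll_d(\log\lambda)^{(d-1)/2}\|\phi\|_2 .
\]
\end{theorem}

The implied constant is independent of $\Sigma$. We are not able to remove
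the logarithm, so that \eqref{eq:BR} itself is not obtained. Already for
$d=2$, removing it uniformly in $\Sigma$ is equivalent to showing that an arc
of length $\lambda^{1/2}$ contains $O(1)$ points of $\E$ (see \cite{HZ}). This
is a well-known problem, discussed by Cilleruelo and Granville \cite{CG}. On
thickening the hyperplane, however, we get estimates in which $\lambda$ plays
no role.

\begin{theorem}\label{t:slab}
Let $d\geq2$, let $B\subset\R^d$ be a ball of radius $1$ and let $H$ be a
hyperplane. Then every eigenfunction $\phi$ satisfies
\begin{equation}\label{eq:slab}
\int_{\{x\in B:\,\dist(x,H)\leq\delta\}}|\phi(x)|^2\dd x
\ll_d\delta\Bigl(\log\frac1\delta\Bigr)^{d-1}\|\phi\|_2^2
\end{equation}
for $0<\delta\leq\frac12$. Consequently, for $0\leq\beta<1$ we have
\begin{equation}\label{eq:hardy}
\int_B\frac{|\phi(x)|^2}{\dist(x,H)^\beta}\dd x\ll_{d,\beta}\|\phi\|_2^2 .
\end{equation}
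\end{theorem}

The range of $\beta$ is optimal, as one sees by taking $\phi=1$. The bound
\eqref{eq:slab} is inherited by all quantum limits on $\T^d$.

In codimension $j\geq2$ the expected loss is $\lambda^{(j-2)/2+\eps}$, and
this is confirmed in \cite{HZ} for rational pieces. No smaller exponent is
possible, as is shown by taking $\Sigma\subset\{0\}^j\times\R^{d-j}$ and
summing $e(\xi\cdot x)$ over $\E\cap(\Z^j\times\{0\}^{d-j})$. Without any
rationality hypothesis we have the following result.

\begin{theorem}\label{t:codim}
Let $\Sigma$ be a flat piece of codimension $j$, where $2\leq j\leq d-1$, and
let $\eps>0$. Then every eigenfunction $\phi$ of frequency $\lambda\geq2$ with
$\|\phi\|_2=1$ satisfies
\[
\|\phi\|_{L^2(\Sigma)}\ll_{d,\eps}
\begin{cases}
\lambda^{(2j-3)/4}(\log\lambda)^{(d-1)/2},&\text{if $j\in\{2,3\}$,}\\
\lambda^{(j-2)/2+\eps},&\text{if $j\geq4$.}
\end{cases}
\]
\end{theorem}

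Thus flat pieces have the expected exponent in every codimension except
possibly $2$ and $3$, where we miss it by $\frac14$. For geodesic segments in
$\T^3$, for example, we obtain $\lambda^{1/4}\log\lambda$ in place of the
bound $\lambda^{1/3+\eps}$ from \cite{HZ}. Sharp bounds in large codimension
are due to Zhang and Zhu \cite{ZZ}, who allow $\Sigma$ to be curved, and we
claim no novelty for the exponent when $j$ is large. The range $j\geq4$ is
included to complete the picture. Its proof adapts the methods of
\cite{BGHM} and \cite{EMM}.

The remaining statements all rest on a bound for integer points on
hypersurfaces. By a \emph{tube} of direction $\theta$, length $r$ and radius
$\eta$, where $\theta$ is a unit vector, we mean a translate of
\[
\{t\theta+u:\ 0\leq t\leq r,\ u\cdot\theta=0,\ |u|\leq\eta\}.
\]
For a real form $Q$ we write $\|Q\|$ for the maximum of $|Q|$ on the unit
sphere.

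\begin{theorem}\label{t:tube}
Let $d\geq2$ and let $F\in\R[x_1,\dots,x_d]$ have degree $D\geq1$ and leading
form $Q$. Let $T$ be a tube of direction $\theta$, length $r\geq2$ and radius
$1$. Suppose that $|Q(\theta)|\geq\kappa\|Q\|$ for some $\kappa>0$. Then
\[
\#\{x\in\Z^d\cap T:F(x)=0\}\ll_{d,D,\kappa}(\log r)^{d-1}.
\]
\end{theorem}

When $\theta$ is a coordinate vector, $\Z^d\cap T$ lies on $O(1)$ lines and
there is nothing to prove. For a typical direction it instead resembles a
$d$-dimensional progression with sides of length $r^{1/d}$, on which a
quadratic polynomial could a priori vanish a power of $r$ times.
Theorem~\ref{t:tube} says that the bound for coordinate tubes survives an
arbitrary rotation, up to logarithms.

For circles centred at the origin, Theorem~\ref{t:tube} follows from the
argument of Cilleruelo and C\'ordoba \cite{CC}, which uses factorisation in
$\Z[i]$. Ramana \cite{Ram} recast that argument as a determinant identity. Our
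proof is a form of the determinant method of Bombieri and Pila \cite{BP} and
Heath-Brown \cite{HB}, and is close in spirit to Fekete's theorem \cite{Fek}
on sets of transfinite diameter less than $1$. The new step is to eliminate
the long direction of the tube by means of the leading form $Q$, working in a
real frame that bears no relation to $\Z^d$. We outline this in
\S\ref{s:prelim}.

\section{Preliminaries}\label{s:prelim}

In this section we describe the plan of the proof and collect some
elementary lemmas. Throughout, $|\cdot|$ is the Euclidean norm, and implied
constants may depend on $d$.

For $1\leq j\leq d-1$ put
\[
N_j(\lambda)=\max_\Pi\#\{\xi\in\E:\dist(\xi,\Pi)\leq1\},
\]
where $\Pi$ runs over the affine subspaces of $\R^d$ of dimension $j$. As
observed by Huang and Zhang \cite{HZ}, restriction to a flat piece of
codimension $j$ is governed by a counting function of this kind. We shall use
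the following version of their observation.

\begin{lemma}\label{l:schur}
Let $\mu$ be a finite positive measure on $\R^d$ whose Fourier transform
vanishes outside a set $K=-K$. Then for $\phi$ as in \eqref{eq:phi} we have
\[
\int|\phi|^2\dd\mu\leq\mu(\R^d)\,\|\phi\|_2^2\,
\max_{\xi\in\E}\#\bigl(\E\cap(\xi+K)\bigr).
\]
\end{lemma}

\begin{proof}
We expand the square and use $|\widehat\mu|\leq\mu(\R^d)$. This bounds the
left hand side by $\mu(\R^d)\sum_{\xi-\xi'\in K}|c_\xi c_{\xi'}|$. Now apply
$2|c_\xi c_{\xi'}|\leq|c_\xi|^2+|c_{\xi'}|^2$.
\end{proof}

Our main task is therefore to bound $N_1(\lambda)$, which we do in
\S\ref{s:tube}. Given $M$ integer zeros of $F$ in a thin tube, we form a
non-singular $M\times M$ matrix by evaluating monomials at them. Its
determinant is a non-zero integer. A monomial of degree $k$ can be as large as
$r^k$ on the tube. However, the equation $F=0$ allows us to trade all but
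$D-1$ powers of the long coordinate for short coordinates. This creates terms
of lower degree, over whose size we have no control, but these disappear under
column operations. What is left of the column decays exponentially in $k$, and
so the average degree of our monomials must be $O(\log rM)$. There are too few
independent monomials of such small degree for $M$ to be large.

The next two lemmas isolate the linear algebra in this argument. Let
$Y\subset\Z^d$ be a set of $M\geq1$ points, and give $\R^Y$ its Euclidean
norm. Let $V_k\subset\R^Y$ be the space of restrictions to $Y$ of real
polynomials of degree at most $k$, with $V_{-1}=\{0\}$, and put
\[
m_k=\dim V_k-\dim V_{k-1}.
\]
By interpolation we have $V_k=\R^Y$ for $k\geq M-1$, so that
$\sum_{k\geq0}m_k=M$.

\begin{lemma}[Determinant inequality]\label{l:det}
Suppose that for each $k\geq0$, the restriction to $Y$ of every monomial of
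degree $k$ in $x_1,\dots,x_d$ lies within distance $B_k>0$ of $V_{k-1}$. Then
\[
\prod_{k\geq0}B_k^{m_k}\geq1 .
\]
\end{lemma}

\begin{proof}
The monomials of degree $k$ span $V_k/V_{k-1}$, so we may select $m_k$ of them
which form a basis of this quotient. List all the selected monomials in order
of increasing degree, and take their values on $Y$ as the columns of an
$M\times M$ matrix. This matrix is non-singular and has integer entries. Hence
its determinant has modulus at least $1$.

The columns of degree less than $k$ span $V_{k-1}$. We may therefore subtract
from each column of degree $k$ its orthogonal projection onto $V_{k-1}$,
without altering the determinant. The resulting column has length at most
$B_k$, and the lemma follows from Hadamard's inequality.
\end{proof}

\begin{lemma}\label{l:degree}
Suppose that $\dim V_k\leq D(k+1)^{d-1}$ for all $k\geq0$. Then
\[
\sum_{k\geq0}(k+1)m_k\geq\frac M2\Bigl(\frac M{2D}\Bigr)^{1/(d-1)}.
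\]
\end{lemma}

\begin{proof}
Put $L=(M/2D)^{1/(d-1)}$. The sum of $m_k$ over $k+1\leq L$ is at most
$DL^{d-1}=M/2$. The other terms therefore contribute at least $LM/2$.
\end{proof}

In \S\ref{s:exp} we shall need some geometry of numbers. Given a lattice
$\Lambda\subset\R^n$ of covolume $1$ and $0\leq i\leq n$, let
$\alpha_i(\Lambda)$ be the maximum of $1/\covol(L)$ over subgroups
$L\subset\Lambda$ of rank $i$. Here the covolume is taken in the real span of
$L$, and $\alpha_0=\alpha_n=1$. Put $\alpha=\max_i\alpha_i$. We recall from
\cite[Lemma~5.6]{EMM} that primitive subgroups $L,L'$ of $\Lambda$ satisfy
\begin{equation}\label{eq:submod}
\covol(L\cap L')\covol(L'')\leq\covol(L)\covol(L'),
\end{equation}
where $L''$ is the smallest primitive subgroup containing $L$ and $L'$.

\begin{lemma}\label{l:gauss}
For any $c>0$ we have
$\sum_{v\in\Lambda}e^{-c|v|^2}\ll_{c,n}\alpha(\Lambda)$.
\end{lemma}

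\begin{proof}
Let $\mu_1,\dots,\mu_i$ be those successive minima of $\Lambda$ which are at
most $1$. Independent vectors realising them generate a group of covolume at
most $\mu_1\dotsm\mu_i$. For $R\geq1$, the standard lattice point estimate now
gives
\[
\#\{v\in\Lambda:|v|\leq R\}\ll_n\frac{R^n}{\mu_1\dotsm\mu_i}
\leq R^n\alpha(\Lambda).
\]
The lemma follows on summing over dyadic ranges of $|v|$.
\end{proof}

\section{Lattice points in tubes}\label{s:tube}

We now prove Theorem~\ref{t:tube}. In this section implied constants may also
depend on $D$ and $\kappa$. Extend $\theta$ to an orthonormal basis of $\R^d$,
and let $(t,u)=(t,u_1,\dots,u_{d-1})$ be the corresponding coordinates. For a
polynomial $P$ in these coordinates, write $|P|_1$ for the sum of the moduli
of its coefficients. We call $P$ \emph{reduced} if it has degree less than $D$
in $t$.

\begin{lemma}[Reduction modulo the leading form]\label{l:reduce}
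There is a constant $C=C(d,D,\kappa)\geq1$ with the following property. For
every monomial $x^a$ of degree $k$ there is a reduced form $P_a(t,u)$ of degree
$k$, such that $|P_a|_1\leq C^k$ and $Q$ divides $x^a-P_a$.
\end{lemma}

\begin{proof}
The coefficient of $t^D$ in $Q$ is $Q(\theta)$, so that
\[
Q/Q(\theta)=t^D-R(t,u)
\]
for a reduced form $R$ of degree $D$. The norm $\|\cdot\|$ is invariant under
rotations, and is equivalent to $|\cdot|_1$ on forms of degree $D$. Hence
$|R|_1\leq C_0$, for some $C_0\geq1$ depending only on $d$, $D$ and $\kappa$.

We take $C=C_0\sqrt d$ and argue by induction on $k$, the case $k=0$ being
clear. Each $x_i$ is a linear form in $(t,u)$ whose coefficients make up a unit
vector, whence $|x_iP_a|_1\leq\sqrt d\,|P_a|_1$. Moreover $x_iP_a$ has degree
at most $D$ in $t$. On replacing $t^D$ by $R$ we obtain a reduced form which is
congruent to $x_ix^a$ modulo $Q$. This last step multiplies $|\cdot|_1$ by at
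most $C_0$.
\end{proof}

We first treat tubes which are thin enough for their radius to overcome the
constant $C$.

\begin{proposition}[Thin tubes]\label{p:thin}
Let $F$ and $\theta$ be as in Theorem~\ref{t:tube}. Let $T$ be a tube of
direction $\theta$, length $r\geq2$ and radius $\eta\leq(2C)^{-2}$. Then
\[
\#\{x\in\Z^d\cap T:F(x)=0\}\ll\Bigl(1+\frac{\log r}{\log(1/\eta)}\Bigr)^{d-1}.
\]
\end{proposition}

\begin{proof}
Let $Y$ be the set in question and let $M=\#Y$, which we may assume to be
positive. Translation by an integer vector does not affect the leading form of
$F$. We may therefore suppose that $0\in Y$, in which case
\begin{equation}\label{eq:size}
|t|\leq r\quad\text{and}\quad|u|\leq2\eta\qquad\text{on $Y$.}
\end{equation}

Let $x^a$ be a monomial of degree $k$. By Lemma~\ref{l:reduce} we have
$x^a-P_a=QS$, where $S$ is zero or a form of degree $k-D$. Since $F$ vanishes
on $Y$, the polynomial $QS$ agrees there with $(Q-F)S$, which has degree less
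than $k$. Thus
\begin{equation}\label{eq:lower}
(x^a-P_a)|_Y\in V_{k-1}.
\end{equation}
This has two consequences. Firstly, it follows by induction on $k$ that $V_k$
is spanned by the reduced monomials $t^iu^b$ of degree at most $k$. There are
at most $D(k+1)^{d-1}$ of these, and so Lemma~\ref{l:degree} is applicable.

Secondly, \eqref{eq:size} shows that a reduced monomial $t^iu^b$ of degree $k$
is bounded on $Y$ by
\[
r^i(2\eta)^{k-i}\leq(r/\eta)^{D-1}(2\eta)^k .
\]
Our hypothesis on $\eta$ gives $2C\eta\leq\eta^{1/2}$. Hence at each point of
$Y$ we have
\[
|P_a|\leq(r/\eta)^{D-1}(2C\eta)^k\leq(r/\eta)^D\eta^{(k+1)/2}.
\]
In view of \eqref{eq:lower}, we may apply Lemma~\ref{l:det} with
\[
B_k=M^{1/2}(r/\eta)^D\eta^{(k+1)/2}.
\]

Taking logarithms in Lemma~\ref{l:det}, and recalling that $\sum_km_k=M$, we
find that
\[
\tfrac12\log(1/\eta)\sum_{k\geq0}(k+1)m_k
\leq M\bigl(\tfrac12\log M+D\log(r/\eta)\bigr).
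\]
We insert Lemma~\ref{l:degree} and divide by $M\log(1/\eta)$. Since
$\log(1/\eta)\geq\log4>1$, this yields
\[
\frac14\Bigl(\frac M{2D}\Bigr)^{1/(d-1)}
\leq\frac12\log M+D\Bigl(1+\frac{\log r}{\log(1/\eta)}\Bigr).
\]
Unless $M\ll1$, the term $\frac12\log M$ is at most half of the left hand
side. In either case the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tube}]
A tube of radius $1$ is covered by $O(1)$ tubes of the same direction and
length, and of radius $(2C)^{-2}$. Apply Proposition~\ref{p:thin} to each of
them.
\end{proof}

\begin{remark}
The hypothesis on $Q(\theta)$ cannot be dropped, even for smooth conics. Apply
a matrix in $\SL_2(\Z)$ with norm of order $J^2$ to the points $(n,n^2)$, for
$1\leq n\leq J$. This produces $J$ integer points on a parabola, inside a tube
of radius $O(1)$ and length $O(J^4)$.
\end{remark}

We may now record what Theorem~\ref{t:tube} gives for spheres.

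\begin{proposition}\label{p:small}
Let $\lambda\geq2$. Then $N_1(\lambda)\ll(\log\lambda)^{d-1}$. Moreover, if
$j\in\{2,3\}$ and $j\leq d-1$, then
\[
N_j(\lambda)\ll\lambda^{j-3/2}(\log\lambda)^{d-1}.
\]
\end{proposition}

\begin{proof}
For $F(x)=|x|^2-\lambda^2$ the hypothesis of Theorem~\ref{t:tube} holds in
every direction, with $\kappa=1$. The points of $\E$ within distance $1$ of a
line lie in a tube of radius $1$ and length $2\lambda$. This gives the first
bound.

Next let $\Pi$ be a plane, parallel to the two-dimensional subspace $V$, and
suppose that some point of $\E$ is within distance $1$ of $\Pi$. Write each
such point as $y+z$, with $y\in V$ and $z\in V^\perp$. The vectors $z$ lie in a
ball of radius $1$ and satisfy $|z|\leq\lambda$, so that $|z|^2$ varies by at
most $4\lambda$. Since $|y|^2+|z|^2=\lambda^2$, it follows that
\begin{equation}\label{eq:annulus}
\rho^2\leq|y|^2\leq\rho^2+4\lambda,
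\end{equation}
where $\rho\leq\lambda$ is the least value of $|y|$ that occurs.

We claim that the annulus \eqref{eq:annulus} is covered by $O(\lambda^{1/2})$
strips of width $1$ in $V$. If $\rho\leq\lambda^{1/2}$ this is clear, since the
annulus then has diameter $O(\lambda^{1/2})$. Otherwise we cut it into
$O(\rho/\lambda^{1/2})$ sectors of angle at most $\lambda^{1/2}/\rho$. If $\nu$
is a unit vector pointing into one such sector, then
\[
\rho-\frac{\lambda}{2\rho}\leq y\cdot\nu\leq\rho+\frac{2\lambda}{\rho}
\]
throughout that sector. As $\lambda/\rho\geq1$, the sector is covered by
$O(\lambda/\rho)$ strips, and the claim follows.

The product of a strip with a unit ball in $V^\perp$ is covered by the unit
neighbourhoods of $O(1)$ lines. Hence
$N_2(\lambda)\ll\lambda^{1/2}N_1(\lambda)$. Finally, inside the ball
$|\xi|\leq\lambda$, the unit neighbourhood of a three-dimensional affine
subspace is covered by those of $O(\lambda)$ planes. Thus
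$N_3(\lambda)\ll\lambda N_2(\lambda)$.
\end{proof}

\section{The circle method bound}\label{s:exp}

Our objective here is the following estimate, which is needed only for the
second case of Theorem~\ref{t:codim}.

\begin{proposition}\label{p:large}
Let $4\leq j\leq d-1$, $\lambda\geq2$ and $\eps>0$. Then
$N_j(\lambda)\ll_\eps\lambda^{j-2+\eps}$.
\end{proposition}

We follow the approach of Buterus, G\"otze, Hille and Margulis \cite{BGHM}, in
which a theta sum is bounded by the function $\alpha$ along an orbit of
$\SL_2(\R)$. The average of $\alpha$ is then estimated by the method of Eskin,
Margulis and Mozes \cite[\S5]{EMM}.

Let $\Pi$ be an affine subspace of dimension $j$, parallel to the linear
subspace $V$. We may assume that some $\xi_0\in\E$ is within distance $1$ of
$\Pi$. Let $A$ be the linear map which acts as $\lambda^{-1}$ on $V$ and as the
identity on $V^\perp$. Put $w(v)=\exp(-2\pi|Av|^2)$ and
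\[
S(\tau)=\sum_{v\in\Z^d}w(v)\,e\bigl(\tau(|v|^2+2\xi_0\cdot v)\bigr).
\]
If $\xi_0+v\in\E$ is within distance $1$ of $\Pi$, then $|Av|^2\leq8$ and
$|v|^2+2\xi_0\cdot v=0$. By orthogonality, therefore,
\begin{equation}\label{eq:circle}
\#\{\xi\in\E:\dist(\xi,\Pi)\leq1\}\ll\int_0^1|S(\tau)|\dd\tau .
\end{equation}

We let $\SL_2(\R)$ act on
$\R^d\oplus\R^d=(V\oplus V)\oplus(V^\perp\oplus V^\perp)$, by the standard
action on $V\oplus V=\R^2\otimes V$ and trivially on the second summand. Up to
an isometry, this representation depends only on $d$ and $j$. Write
\[
g_a=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\qquad
n_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]

\begin{lemma}[Weyl differencing]\label{l:weyl}
For $0\leq\tau\leq1$ we have
\[
|S(\tau)|^2\ll\lambda^j\alpha(g_\lambda n_{2\tau}\Z^{2d}).
\]
\end{lemma}

\begin{proof}
We begin with the inequality
\[
|S(\tau)|^2\leq\sum_{h\in\Z^d}
\Bigl|\sum_{v\in\Z^d}w(v+h)w(v)e(2\tau h\cdot v)\Bigr|,
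\]
in which $w(v+h)w(v)=\exp(-\pi|Ah|^2-4\pi|A(v+h/2)|^2)$. Poisson summation in
$v$ gives
\[
|S(\tau)|^2\ll\lambda^j\sum_{m,h\in\Z^d}
\exp\Bigl(-\frac\pi4|A^{-1}(m+2\tau h)|^2-\pi|Ah|^2\Bigr).
\]
On $V^\perp\oplus V^\perp$ the shear $(m,h)\mapsto(m+2\tau h,h)$ distorts
lengths by a bounded factor. Hence the summand is at most
$\exp(-c|g_\lambda n_{2\tau}(m,h)|^2)$ for an absolute constant $c>0$, and we
conclude by Lemma~\ref{l:gauss}.
\end{proof}

\begin{lemma}\label{l:vector}
Let $j\geq4$ and $a\geq2$. For $0\leq i\leq2d$ and any non-zero
$v\in\bigwedge^i\R^{2d}$ we have
\[
\int_{-3}^3|g_an_sv|^{-1/2}\dd s\ll a^{j/2-2}|v|^{-1/2}.
\]
\end{lemma}

\begin{proof}
The eigenvalues of $g_a$ on $\bigwedge^i\R^{2d}$ are at most $a^j$. Thus each
irreducible constituent has dimension $k+1$ for some $k\leq j$. On fixing a
decomposition and retaining only the largest component of $v$, we reduce to the
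case of one such constituent. We realise it on polynomials $p$ of degree at
most $k$, with
\[
(g_an_sp)(X)=a^kp(s+X/a^2).
\]
The case $k=0$ is trivial, so let $k\geq1$.

The norm of a polynomial of bounded degree is comparable to its Mahler measure.
Hence
\[
\frac{|g_an_sp|}{|p|}\gg a^k\prod_z\frac{\max\{a^{-2},|s-z|\}}{\max\{1,|z|\}},
\]
where $z$ runs over the complex roots of $p$ with multiplicity. For
$|s|\leq3$, the roots with $|z|\geq6$ contribute factors of order $1$. We
discard them, and then pad the product with the bounded factors corresponding
to $z=0$. This shows that
\[
|g_an_sp|\gg a^k|p|\prod_{l=1}^k\max\{a^{-2},|s-z_l|\},
\]
for certain $z_1,\dots,z_k\in\C$ independent of $s$. By H\"older's inequality
our integral is
\[
\ll a^{-k/2}|p|^{-1/2}\sup_{z\in\C}\int_{-3}^3\max\{a^{-2},|s-z|\}^{-k/2}\dd s .
\]
The last integral is $O(\log a)$ for $k\leq2$ and $O(a^{k-2})$ for $k\geq3$.
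The result follows, since $\max\{1,a^{k/2-2}\}\leq a^{j/2-2}$.
\end{proof}

\begin{lemma}\label{l:average}
Let $j\geq4$, $\lambda\geq2$ and $\eps>0$. Then
\[
\int_0^2\alpha(g_\lambda n_s\Z^{2d})^{1/2}\dd s\ll_\eps\lambda^{j/2-2+\eps}.
\]
\end{lemma}

\begin{proof}
Let $a\geq2$ be a parameter. Put $f_i=\alpha_i^{1/2}$, and define
\[
\mathcal Af(\Lambda)=\frac16\int_{-3}^3f(g_an_s\Lambda)\dd s
\]
for functions $f$ on lattices of covolume $1$. Let $\omega=\omega(a,d)\geq1$
bound the norms of $(g_an_s)^{\pm1}$ on all exterior powers, for $|s|\leq3$.
We claim that for $0<i<2d$ we have
\begin{equation}\label{eq:system}
\mathcal Af_i\leq C_1a^{j/2-2}f_i
+\omega\max_{1\leq k\leq\min\{i,2d-i\}}(f_{i-k}f_{i+k})^{1/2},
\end{equation}
where $C_1\geq1$ depends only on $d$.

Indeed, let $L\subset\Lambda$ realise $\alpha_i(\Lambda)$. Suppose first that
every other primitive subgroup of rank $i$ has covolume at least
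$\omega^2\covol(L)$. Then $g_an_sL$ realises $\alpha_i(g_an_s\Lambda)$ for all
$|s|\leq3$, and Lemma~\ref{l:vector} bounds $\mathcal Af_i(\Lambda)$ by the
first term in \eqref{eq:system}. Otherwise there is a primitive subgroup
$L'\neq L$ of rank $i$ with $\covol(L')<\omega^2\covol(L)$. If $L\cap L'$ has
rank $i-k$, then $k\geq1$ and \eqref{eq:submod} gives
\[
\alpha_i(g_an_s\Lambda)\leq\omega\alpha_i(\Lambda)
\leq\omega^2\bigl(\alpha_{i-k}(\Lambda)\alpha_{i+k}(\Lambda)\bigr)^{1/2}.
\]
This establishes \eqref{eq:system}.

Now put $q(i)=i(2d-i)$, $\gamma=(2d\omega)^{-1}$ and
$\Phi=\sum_{i=0}^{2d}\gamma^{q(i)}f_i$. Since
$q(i)=k^2+\frac12(q(i-k)+q(i+k))$, we have
$\gamma^{q(i)}(f_{i-k}f_{i+k})^{1/2}\leq\gamma\Phi$ for $k\geq1$. As $f_0$ and
$f_{2d}$ are constant, it follows from \eqref{eq:system} that
\[
\mathcal A\Phi\leq(C_1a^{j/2-2}+1)\Phi\leq a^{j/2-2+\eps}\Phi,
\]
provided that we fix $a$ so large that $a^\eps\geq2C_1$.

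Choose $m\geq1$ with $a^{m-1}<\lambda\leq a^m$. We have
\[
g_an_{s_m}\dotsm g_an_{s_1}=g_{a^m}n_s,\qquad
s=s_1+a^{-2}s_2+\dots+a^{2-2m}s_m .
\]
Here $|s-s_1|\leq1$ when all the $s_l$ lie in $[-3,3]$. Thus, for fixed
$s_2,\dots,s_m$, the variable $s$ covers $[0,2]$ as $s_1$ varies. It follows
that
\[
\int_0^2\Phi(g_{a^m}n_s\Z^{2d})\dd s\leq6\,\mathcal A^m\Phi(\Z^{2d})
\ll a^{m(j/2-2+\eps)},
\]
since $\alpha_i(\Z^{2d})=1$ for all $i$. Finally $\alpha^{1/2}\ll_a\Phi$, and
replacing $a^m$ by $\lambda$ changes either side by a factor $O_a(1)$. As $a$
depends only on $d$ and $\eps$, the lemma follows.
\end{proof}

On combining Lemmas~\ref{l:weyl} and~\ref{l:average}, we see that the integral
in \eqref{eq:circle} is $O_\eps(\lambda^{j/2}\cdot\lambda^{j/2-2+\eps})$,
uniformly in $\Pi$. This proves Proposition~\ref{p:large}.

\section{The restriction estimates}\label{s:final}

It remains to deduce Theorems~\ref{t:main}, \ref{t:slab} and~\ref{t:codim}.
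For each $m\geq1$ fix a non-negative Schwartz function $\chi_m$ on $\R^m$ which
is at least $1$ on the unit ball, and whose Fourier transform is supported in
the unit ball.

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:codim}]
A flat piece $\Sigma$ of codimension $j$ is contained in a set
$\{x_0+y:y\in W,\ |y|\leq1\}$, where $W$ is a linear subspace of dimension
$d-j$. Identify $W$ isometrically with $\R^{d-j}$, and let $\mu$ be the measure
$\chi_{d-j}(y)\dd y$ on $x_0+W$. Then $\mu$ dominates the surface measure on
$\Sigma$ and has mass $O(1)$. Its Fourier transform vanishes outside the unit
neighbourhood of $W^\perp$. Hence Lemma~\ref{l:schur} gives
\[
\|\phi\|_{L^2(\Sigma)}^2\ll N_j(\lambda)\|\phi\|_2^2 .
\]
Both theorems now follow from Propositions~\ref{p:small} and~\ref{p:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:slab}]
Let $\theta$ be a unit normal to $H$, and let $x_0$ be the point of $H$ nearest
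to the centre of $B$. Write $x=x_0+y+t\theta$ with $y\cdot\theta=0$. On the
domain of integration in \eqref{eq:slab} we have $|y|\leq1$ and
$|t|\leq\delta$. We therefore take
\[
\dd\mu=\chi_{d-1}(y)\chi_1(t/\delta)\dd y\dd t .
\]
This measure has mass $O(\delta)$, and its Fourier transform vanishes outside a
tube of radius $1$ and length $2/\delta$, centred at the origin. By
Theorem~\ref{t:tube}, each translate of this tube contains
$O((\log(1/\delta))^{d-1})$ points of $\E$. Thus Lemma~\ref{l:schur} yields
\eqref{eq:slab}.

For \eqref{eq:hardy}, the region $\dist(x,H)>\frac12$ contributes
$O(\|\phi\|_2^2)$. We divide the rest of $B$ according to the dyadic size of
$\dist(x,H)$ and apply \eqref{eq:slab}. This contributes
\[
\ll\|\phi\|_2^2\sum_{k\geq1}2^{-k(1-\beta)}k^{d-1}\ll_\beta\|\phi\|_2^2,
\]
as required.
\end{proof}

\begin{remark}
Theorem~\ref{t:tube} does not require $F$ to have rational coefficients. The
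proofs of Theorems~\ref{t:main} and~\ref{t:slab} therefore apply whenever $\E$
is the set of integer points on a level set of a real polynomial with definite
leading form $Q$. The constants then depend on $Q$, and $\lambda$ is to be read
as $2+\max_{\xi\in\E}|\xi|$. In particular, after a linear change of variables,
both theorems hold on every flat torus.
\end{remark}

\end{document}
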